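\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=black}

\newtheorem{thm}{Theorem}[section]
\newtheorem{letteredthm}{Theorem}
\renewcommand{\theletteredthm}{\Alph{letteredthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\bC{{\mathbb C}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}
\thispagestyle{empty}
\title{Jordan curves inscribe all sufficiently thin rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma \subset \bC$ be an arbitrary Jordan curve.
We prove that there exists $\epsilon > 0$ such that for every $0 < \theta < \epsilon$, some rectangle whose diagonals cross at angle $\theta$ has all four vertices on $\gamma$.
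The same holds for all sufficiently thin isosceles trapezoids.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

We say that a Jordan curve $\gamma \subset \bC$ \emph{inscribes} a quadrilateral if some orientation-preserving similarity carries its four vertices into $\gamma$.
Toeplitz asked in 1911 whether each Jordan curve inscribes a square \cite{toeplitz}.
The Rectangular and Trapezoidal Peg Problems ask the same about every rectangle and every isosceles trapezoid.
All three questions remain open.
Following Greene and Lobb, we call a rectangle whose diagonals cross at angle $\theta \in (0,\pi)$ a \emph{$\theta$-rectangle}.
We write $2R$ for the diameter of $\gamma$ and $A$ for the area that it encloses, and we set $B(\gamma) = A/R^2$.

The answers are affirmative under various hypotheses on the curve.
Schnirelmann found squares in sufficiently smooth curves \cite{schnirelmann}, and Greene and Lobb found all rectangles, and then all cyclic quadrilaterals, in smooth curves \cite{gl1,gl2}.
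Matschke proved that every convex Jordan curve inscribes every isosceles trapezoid \cite{matschke}; the case of rectangles is due to Akopyan and Avvakumov \cite{aa}.
Asano and Ike found all rectangles in the curves that admit a continuous Legendrian lift, which include the rectifiable ones \cite{ai1}; see \cite{ai2,lipan} for more on this class.
Barber obtained intervals of isosceles trapezoids in certain non-smooth curves \cite{barber}.

Few results apply to every Jordan curve.
Vaughan showed that there is always some inscribed rectangle \cite{meyerson}, and Schwartz that at most four points of the curve fail to be a vertex of one \cite{schwartz}.
Neither result controls the shape of the rectangle.
Recently, Greene and Lobb used spectral invariants in Floer homology to prove that the set
\[
\cS(\gamma) = \{ \theta \in (0,\pi) : \gamma \textup{ inscribes a $\theta$-rectangle} \}
\]
has measure at least $B(\gamma)$ \cite[Theorem A]{gl4}.
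Their argument produces a measurable set by a limiting process.
It yields an interval of angles only under an additional hypothesis, such as rectifiability \cite[Theorem A]{gl3}, \cite[Theorem B]{gl4}.

In this note we obtain an interval for every Jordan curve.

\begin{letteredthm}
\label{thm:main}
For every Jordan curve $\gamma \subset \bC$, there exists $\epsilon > 0$ such that $\gamma$ inscribes a $\theta$-rectangle for all $0 < \theta < \epsilon$.
Moreover, $\gamma$ inscribes every isosceles trapezoid whose two parallel sides have length at most $\epsilon$ times its height.
\end{letteredthm}

\noindent
Thus the set of angles in the theorem of Greene and Lobb may be taken to contain $(0,\epsilon) \cup (\pi-\epsilon,\pi)$.
Their lower bound $B(\gamma)/k$ for the measure of $\cS(\gamma) \cap [0,\pi/k]$ \cite[Scholium 2.3]{gl4} improves to the optimal value $\pi/k$ for all large $k$.
To our knowledge, it was not previously known that $\cS(\gamma)$ has an interior point.

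Theorem \ref{thm:main} follows from a result about quadrilaterals which need not be cyclic.
For $a,b \in \bC$, let $Q(a,b)$ denote the similarity class of the quadrilateral with vertices
\[
x, \quad x + a(x-y), \quad y, \quad y + b(y-x) \qquad (x \ne y).
\]
Call it \emph{$\epsilon$-thin} if $0 < |a|,|b| \le \epsilon$ and the arguments of $a$ and $b$ lie within $\epsilon$ of $\pi/2$.
Such a quadrilateral has two short opposite sides, each nearly perpendicular to the diagonal $\overline{xy}$.
For example, a $\theta$-rectangle has $a = b = (e^{i\theta}-1)/2$, so it is $(\theta/2)$-thin.

\begin{letteredthm}
\label{thm:quad}
A Jordan curve inscribes all $\epsilon$-thin quadrilaterals for some $\epsilon > 0$ if and only if it is not a convex curve of constant width.
\end{letteredthm}

For elongated curves, the interval can be made explicit.

\begin{letteredthm}
\label{thm:explicit}
Suppose that a Jordan curve $\gamma$ lies in the strip $|\im z| \le h/2$ and encloses two open disks of radius $r$ whose centers $o_0,o_1$ satisfy $\re(o_0-o_1) \ge 4h$.
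Then $\gamma$ inscribes every $\epsilon$-thin quadrilateral with $\epsilon < r/2R$.
In particular, it inscribes a $\theta$-rectangle for all $0 < \theta < r/R$.
\end{letteredthm}

\noindent
For two distant disks joined by a corridor of negligible area, $r/R$ is about $\sqrt{B(\gamma)/2\pi}$.
Hence this interval can be longer than $B(\gamma)$ by an arbitrarily large factor.

These results fall short of the Rectangular Peg Problem.
The constant $\epsilon$ in Theorem \ref{thm:main} depends on the curve, and we do not prove that it can be taken to equal $B(\gamma)$, as it can for rectangles in rectifiable curves.
In particular, outside the setting of Theorem \ref{thm:explicit}, we do not improve the numerical bound on the total measure of $\cS(\gamma)$.

The proofs use no symplectic geometry and no approximation of $\gamma$.
They begin with the observation, used in \cite{gl3,gl4}, that thin inscribed rectangles lie close to binormals.
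A diameter is a binormal which every curve possesses, and we locate the quadrilaterals near the diameters by a degree argument.
Our tools are classical: Hopf's continuous angle function on the space of chords \cite{hopf1}, a variant of the horizontal chord theorem of L\'evy and Hopf \cite{hopf2}, and a selection of points in the manner of Riesz's rising sun lemma.
The main new step is Proposition \ref{prop:gate}, which shows that either the boundary conditions for the degree argument can be met or the family of diameters continues.
Matschke's theorem is needed only for curves of constant width.

Section \ref{sec:proofs} deduces the three theorems from two statements, the Degree Property and the Trapping Property.
Section \ref{sec:degree} proves the first.
Section \ref{sec:diameters} collects facts about diameters, Section \ref{sec:gates} proves Proposition \ref{prop:gate}, and Section \ref{sec:trapping} assembles these into a proof of the second.

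\section{Proofs of Theorems \ref{thm:main}, \ref{thm:quad}, and \ref{thm:explicit}}
\label{sec:proofs}

We first set up the framework and prove Theorem \ref{thm:explicit}, which shows the method in its simplest form.

Parametrize the curve by a continuous $1$-periodic map $\gamma : \bR \to \bC$ which is injective on $[0,1)$.
The space of chords
\[
\cP = \{ (s,t) \in \bR^2 : s < t < s+1 \}
\]
is convex, so there exists a continuous function $\Lambda : \cP \to \bC$ with
\[
\exp \Lambda(s,t) = \gamma(t) - \gamma(s).
\]
It is unique up to adding a multiple of $2\pi i$.
We call $\alpha = \im \Lambda$ the \emph{chord angle}.
It is real-valued, and it may be unbounded near the diagonal $s=t$.
For $\psi < \psi' < \psi+\pi$, let
\[
\Sigma(\psi,\psi') = \{ \lambda e^{i\tau} : \lambda > 0, \ \psi < \tau < \psi' \}.
\]
This open sector is convex, and we denote its closure by $\overline\Sigma(\psi,\psi')$.

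Let $I \subset \bR$ be a compact interval of length less than $1$, and let $\rho > 0$.
We say that $I$ \emph{turns through $(\psi,\psi')$ at scale $\rho$} if, for some choice of $\Lambda$, there exists a path $(0,1) \to \cP \cap (I \times I)$ along which
\begin{enumerate}
\item $t-s \to 0$ at both ends;
\item $\alpha \le \psi$ near the initial end, and $\alpha \ge \psi'$ near the terminal end; and
\item $|\gamma(t)-\gamma(s)| \ge \rho$ whenever $\psi < \alpha < \psi'$.
\end{enumerate}
In words, a chord of the arc $\gamma(I)$ can swing across these directions without being short while it does so.
Two such arcs contain chords which solve any pair of coupled equations with values in the corresponding sectors:

\begin{itemize}
\item {\bf Degree Property:}
for $j=0,1$, suppose that $I_j$ turns through $(\psi_j,\psi_j')$ at scale $\rho$, and let $v_j : I_0 \times I_1 \to \Sigma(\psi_j,\psi_j')$ be a continuous map with $|v_j| < \rho$.
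Then there exist $s_j < t_j$ in $I_j$ such that
\[
\gamma(t_j) - \gamma(s_j) = v_j(s_0,s_1), \qquad j=0,1.
\]
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Orient $\gamma$ counterclockwise.
By Lemma \ref{lem:disk} below, for $j=0,1$ there exists an interval $I_j$ which turns through $(\pi/4+j\pi, 3\pi/4+j\pi)$ at scale $r$, and such that
\[
(-1)^j \re(z-o_j) \ge -|\im(z-o_j)| \ge -h \quad \textup{for all } z \in \gamma(I_j).
\]
Write $x = \gamma(s_0)$ and $y = \gamma(s_1)$ for $(s_0,s_1) \in I_0 \times I_1$.
Then $\re(x-y) \ge 2h$ and $|\im(x-y)| \le h$, so $|\arg(x-y)| \le \arctan(1/2) < 1/2$.

Let $Q(a,b)$ be $\epsilon$-thin, with $\epsilon < r/2R$.
Since $r \le h/2$ and $2R \ge 4h$, we have $\epsilon < 1/8$.
As $1/2 + 1/8 < \pi/4$, the maps $v_0 = a(x-y)$ and $v_1 = b(y-x)$ take values in the required sectors.
Their moduli are at most $2R\epsilon < r$.
The Degree Property gives $x \ne y$ such that the four points $x$, $x+a(x-y)$, $y$, $y+b(y-x)$ lie on $\gamma$.
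\end{proof}

For a general curve, the two arcs come from the next statement, whose proof occupies Sections \ref{sec:diameters}--\ref{sec:trapping}.

\begin{itemize}
\item {\bf Trapping Property:}
suppose that $\gamma$ is not a convex curve of constant width.
For a suitable orientation of $\gamma$, there exist intervals $I_0,I_1$, angles $\phi_- < \phi_+ < \phi_- + \pi$, and constants $c,\rho > 0$ such that:
\begin{itemize}
\item[(T1)] $I_j$ turns through $(\phi_- + \pi/2 + j\pi, \, \phi_+ + \pi/2 + j\pi)$ at scale $\rho$, for $j = 0,1$;
\item[(T2)] if $x \in \gamma(I_0)$, $y \in \gamma(I_1)$, and $|x-y| \ge c$, then $x-y \in \Sigma(\phi_-,\phi_+)$; and
\item[(T3)] if $s_j < t_j$ lie in $I_j$, if $|\gamma(s_0)-\gamma(s_1)| \le 2c$, and if both vectors $\gamma(t_j)-\gamma(s_j)$ have length at most $c$, then the angle between these vectors is less than $\pi/2$.
\end{itemize}
\end{itemize}

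\noindent
Condition (T3) is only needed in an exceptional case in which the two arcs overlap.

\begin{proof}[Proof of Theorem \ref{thm:quad}]
Suppose that $\gamma$ is not a convex curve of constant width, and apply the Trapping Property.
Choose a continuous function $\chi : \bR \to [0,1]$ which equals $0$ on $(-\infty,c]$ and $1$ on $[2c,\infty)$, and choose a vector $e \in \Sigma(\phi_-,\phi_+)$.
With $x = \gamma(s_0)$ and $y = \gamma(s_1)$ as before, define
\[
v(s_0,s_1) = \chi(|x-y|) \, (x-y) + \big(1-\chi(|x-y|)\big) \, e.
\]
By (T2) and convexity, $v$ maps $I_0 \times I_1$ onto a compact subset of $\Sigma(\phi_-,\phi_+)$.
Hence there exists $0 < \epsilon < \pi/4$ such that, whenever $Q(a,b)$ is $\epsilon$-thin, the maps $v_0 = av$ and $v_1 = -bv$ take values in the two sectors determined by (T1) and have modulus less than $\min(c,\rho)$.

The Degree Property gives $s_j < t_j$ in $I_j$ with
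\[
\gamma(t_0) - \gamma(s_0) = a \, v(s_0,s_1), \qquad \gamma(t_1) - \gamma(s_1) = -b \, v(s_0,s_1).
\]
The angle between these vectors is at least $\pi - 2\epsilon > \pi/2$, so $|x-y| > 2c$ by (T3).
Therefore $v(s_0,s_1) = x-y$, and $\gamma$ inscribes $Q(a,b)$.

Conversely, suppose that $\gamma$ is a convex curve of constant width, necessarily $2R$.
Fix $\tau \in (0,\pi)$ with $\tau \ne \pi/2$.
It suffices to show that $\gamma$ does not inscribe the parallelogram $Q(a,a)$ with $a = \lambda e^{i\tau}$ once $\lambda > 0$ is small enough.
Otherwise, there is a sequence of such inscriptions with $\lambda \to 0$ whose diagonals $(x_n,y_n)$ converge to a pair $(x,y)$.
The curve is strictly convex, so it is locally the graph of a strictly convex function, and such a graph does not contain the vertices of a parallelogram.
Hence $x \ne y$.
The lines containing the two short sides converge to distinct parallel support lines at $x$ and $y$.
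Their distance is $|x-y| \sin \tau < 2R$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\gamma$ is convex, then it inscribes every isosceles trapezoid, rectangles included \cite{matschke}.
Otherwise, Theorem \ref{thm:quad} supplies $\epsilon > 0$ such that $\gamma$ inscribes all $\epsilon$-thin quadrilaterals.
These include the $\theta$-rectangles with $\theta < \epsilon$.
The isosceles trapezoid with vertices $k+ih$, $-k+ih$, $-l$, $l$, where $k,l,h > 0$, is $Q(a,b)$ for
\[
a = \frac{-2k}{k+l+ih}, \qquad b = \frac{-2l}{k+l+ih}.
\]
Both numbers have argument $\pi/2 + \arctan((k+l)/h)$, so the trapezoid is $\epsilon$-thin if $2k,2l \le \epsilon h$.
\end{proof}

We close the section with the lemma invoked for Theorem \ref{thm:explicit}.

\begin{lem}
\label{lem:disk}
Suppose that $\gamma$ is oriented counterclockwise and encloses the open disk of radius $r$ about $o$.
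For every $\phi \in \bR$, there exists an interval $I$ which turns through $(\phi+\pi/4,\phi+3\pi/4)$ at scale $r$, and such that $\gamma(I)$ avoids the quadrant $W = o + \Sigma(\phi+3\pi/4,\phi+5\pi/4)$.
\end{lem}

\begin{proof}
We may assume that $o = 0$ and $\phi = 0$.
A continuous argument of $\gamma$ increases by $2\pi$ over each period.
Hence there is an interval $I = [m,n]$ on which it passes from $-3\pi/4$ to $3\pi/4$ and lies strictly between these values in the interior.
This interval has length less than $1$, and $\gamma(I)$ meets $\overline W$ only in its endpoints.

Put $e = e^{i\pi/4}$, so that $W$ is the quadrant spanned by $ie$ and $-e$.
We have $\gamma(m) = -\lambda e$ and $\gamma(n) = \lambda' ie$ with $\lambda,\lambda' \ge r$.
Choose $\Lambda$ so that $\pi/4 < \alpha(m,n) < 3\pi/4$.
Consider the path of chords which runs through $(m,t)$ as $t$ increases from $m$ to $n$, and then through $(s,n)$ as $s$ increases from $m$ to $n$.

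On the first leg, $\gamma(t) - \gamma(m)$ never lies in $\overline W$, so $-3\pi/4 < \alpha < 3\pi/4$ by continuity.
If $\alpha > \pi/4$, then $\gamma(t)-\gamma(m) = \mu e + \nu ie$ with $\mu,\nu > 0$.
Since $\gamma(t) \notin W$, we have $\mu \ge \lambda$, so the chord has length at least $r$.
In particular, $\alpha \le \pi/4$ near the start of the path.
Symmetrically, on the second leg we have $\pi/4 < \alpha < 7\pi/4$, and the chord has length at least $r$ if $\alpha < 3\pi/4$.
Thus the path has the three required properties.
\end{proof}

\section{The Degree Property}
\label{sec:degree}

The idea is to take logarithms, so that each equation asks for $\Lambda$ to hit a moving target in a convex set.

\begin{proof}[Proof of the Degree Property]
Fix $j$, and choose the branch $\Lambda_j$ of $\Lambda$ and the path which show that $I_j$ turns.
The image of the path under $\Lambda_j$ avoids the half-strip
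\[
K_j = \{ z \in \bC : \re z < \log \rho, \ \psi_j < \im z < \psi_j' \}.
\]
Write $v_j = \exp k_j$, where $k_j : I_0 \times I_1 \to K_j$ is continuous.
Let $K_j' \subset K_j$ be the convex hull of the image of $k_j$, which is compact.

Truncate the path near both of its ends, and join the two new endpoints by a line segment.
This gives a loop in the convex set $\cP \cap (I_j \times I_j)$.
If we truncate close enough to the ends, then $t-s$ is so small along the segment that $\re \Lambda_j < \re k$ on it for all $k \in K_j'$.
We may also assume that $\alpha \le \psi_j$ at the initial point of the truncated path and $\alpha \ge \psi_j'$ at its terminal point.

The image of this loop under $\Lambda_j$ avoids $K_j'$, and we claim that it winds once around each $k \in K_j'$.
The leftward horizontal ray from $k$ lies in $K_j$.
Hence the argument of $\Lambda_j - k$ has a continuous branch with values in $(-\pi,\pi)$ along the truncated path.
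It starts in $(-\pi,-\pi/2)$ and ends in $(\pi/2,\pi)$.
Along the segment it remains in $(\pi/2,3\pi/2)$, so it returns to its initial value plus $2\pi$, as claimed.

Extend the loop to a continuous map $f_j = (s_j,t_j) : D \to \cP \cap (I_j \times I_j)$ of the closed disk.
Define $F = (F_0,F_1) : D \times D \to \bC^2$ by
\[
F_j(d_0,d_1) = \Lambda_j(f_j(d_j)) - k_j(s_0(d_0),s_1(d_1)).
\]
Deform each $k_j$ linearly to a constant in $K_j'$.
Throughout the deformation, $F_j \ne 0$ whenever $d_j \in \partial D$, so $F$ has no zero on $\partial(D \times D)$.
At the end, $F$ is the product of two maps $D \to \bC$, each of degree $1$ over the origin.
Therefore the original map $F$ has degree $1$ over the origin, and so it has a zero.
Exponentiating gives the desired chords.
\end{proof}

\section{Diameters}
\label{sec:diameters}

This section describes how the chord angle behaves at the endpoints of diameters.
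We fix a branch of $\Lambda$ from now on.
The first lemma is the secant form of Hopf's Umlaufsatz \cite{hopf1}.

\begin{lem}
\label{lem:hopf}
For one of the two orientations of $\gamma$, we have $\alpha(t,s+1) = \alpha(s,t) + \pi$ for all $(s,t) \in \cP$.
\end{lem}

\begin{proof}
The difference $\alpha(t,s+1) - \alpha(s,t)$ is continuous and is an odd multiple of $\pi$, so it is constant.
It changes sign when the orientation is reversed.
To compute it, choose $s < t < u < s+1$ which parametrize three extreme points of the convex hull of $\gamma$.
The chords issuing from an extreme point lie in a closed half-plane, so each of the differences
\[
\alpha(s,u) - \alpha(s,t), \qquad \alpha(t,u) - \alpha(s,u), \qquad \alpha(t,s+1) - \alpha(t,u)
\]
has absolute value at most $\pi$.
Modulo $2\pi$, they are the signed interior angles of the triangle on these three points.
Hence they equal these angles, and their sum is $\pm\pi$.
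\end{proof}

We adopt this orientation.
Applying the lemma twice gives $\alpha(s+1,t+1) = \alpha(s,t) + 2\pi$.

Let $\Phi \subset \bR$ be the set of directions of diameters:
\[
\Phi = \{ \phi \in \bR : x - y = 2R e^{i\phi} \textup{ for some } x,y \in \gamma \}.
\]
It is closed, nonempty, and $\pi$-periodic.
For such a pair, $\gamma$ lies in the closed disk of radius $2R$ about $y$.
Hence $x$ is the unique point of the convex hull of $\gamma$ which maximizes $\re(e^{-i\phi}z)$, and in particular it is an extreme point.
We denote it by $x(\phi)$, and we set $y(\phi) = x(\phi+\pi)$.
By uniqueness and compactness, $x(\phi)$ is continuous on $\Phi$.

If $\Phi = \bR$, then the convex hull has constant width and its whole boundary lies on $\gamma$.
In that case $\gamma$ equals this boundary, so it is a convex curve of constant width.

\begin{lem}
\label{lem:param}
For each $\phi \in \Phi$, there is a unique $p(\phi) \in \bR$ such that $\gamma(p(\phi)) = x(\phi)$ and
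\begin{align}
\phi + \pi/2 &< \alpha(p(\phi),t) < \phi + 3\pi/2 && \textup{for } p(\phi) < t < p(\phi)+1, \label{e:forward} \\
\phi - \pi/2 &< \alpha(s,p(\phi)) < \phi + \pi/2 && \textup{for } p(\phi)-1 < s < p(\phi). \label{e:backward}
\end{align}
The function $p : \Phi \to \bR$ is continuous and nondecreasing, and
\[
p(\phi) < p(\phi+\pi) < p(\phi+2\pi) = p(\phi)+1.
\]
\end{lem}

\begin{proof}
Any parameter of $x(\phi)$ satisfies \eqref{e:forward} up to a multiple of $2\pi$, which is independent of $t$.
Adding $1$ to the parameter adds $2\pi$ to $\alpha$, so exactly one parameter satisfies \eqref{e:forward}, and $p(\phi+2\pi) = p(\phi)+1$.
Lemma \ref{lem:hopf} converts \eqref{e:forward} into \eqref{e:backward}.
The function $p$ is continuous because $x(\phi)$ is continuous and \eqref{e:forward}, tested at $t = p(\phi)+1/2$, is an open condition.

Combining the two inequalities gives
\begin{equation}
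\label{e:between}
\phi + \pi/2 < \alpha(p(\phi),p(\phi')) < \phi' + \pi/2 \quad \textup{whenever } p(\phi) < p(\phi') < p(\phi)+1.
\end{equation}
Suppose that $\phi < \phi'$ but $p(\phi') < p(\phi)$.
Choose an integer $k \ge 0$ such that $p(\phi)-1 < p(\phi'+2\pi k) \le p(\phi)$.
If the last inequality is strict, then \eqref{e:between} gives $\phi' + 2\pi k < \phi$.
If not, then $k \ge 1$, and \eqref{e:forward} gives $|\phi'+2\pi k - \phi| < \pi$.
Both conclusions are false, so $p$ is nondecreasing.
The strict inequalities follow from $x(\phi) \ne x(\phi+\pi)$.
\end{proof}

\begin{lem}
\label{lem:diameters}
Let $\psi,\psi' \in \Phi$.
\begin{enumerate}
\item[(a)] We have $x(\psi) - y(\psi') = \lambda e^{i\psi} + \mu e^{i\psi'}$ for some $\lambda,\mu \ge 0$.
\item[(b)] If $x(\psi) = x(\psi')$ and $|\psi-\psi'| < \pi$, then $|\psi-\psi'| \le \pi/3$.
\item[(c)] Every interior point of $p(\Phi)$ has a neighborhood $N \subset \bR$ such that any two values of $\alpha$ on $\cP \cap (N \times N)$ differ by less than $\pi/2$.
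\end{enumerate}
\end{lem}

\begin{proof}
(a) Any two diameters meet.
Otherwise they would be opposite sides of a convex quadrilateral, whose diagonals would have total length greater than $4R$.
If $o$ is a common point of the two diameters in question, then write $x(\psi) - y(\psi') = (x(\psi)-o) + (o-y(\psi'))$.

(b) We have $4R \sin(|\psi-\psi'|/2) = |y(\psi)-y(\psi')| \le 2R$.

(c) Let $q$ be an interior point of $p(\Phi)$.
By \eqref{e:forward} and (b), the set $p^{-1}(q)$ has diameter at most $\pi/3$.
Since $p$ is continuous and proper, $q$ has a neighborhood $N \subset p(\Phi)$ whose preimage has diameter less than $\pi/2$.
Now apply \eqref{e:between}.
\end{proof}

\section{Gates}
\label{sec:gates}

Starting from the two ends of a diameter, we follow $\gamma$ forward until its short chords first tilt inward by a given angle $\sigma$.
We aim to find $\sigma$ such that the segments joining the two arcs traversed have all tilted by less than $\sigma$.

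Fix $\phi \in \Phi$.
For $j=0,1$, put $p_j = p(\phi+j\pi)$, and define real-valued functions $\xi_j,\zeta_j,\beta_j$ by
\[
\xi_j(t) + i\zeta_j(t) = \frac{\gamma(t) - \gamma(p_j)}{i e^{i(\phi+j\pi)}}, \qquad \beta_j = \alpha - \phi - \pi/2 - j\pi.
\]
Thus $\xi_j$ measures displacement along the support line at $\gamma(p_j)$, $\zeta_j$ measures depth below this line, and $\beta_j$ is the chord angle in these coordinates.
We treat one value of $j$ at a time, and for now we omit it from the names of the functions.
By \eqref{e:forward},
\begin{equation}
\label{e:start}
0 < \beta(p_j,t) < \pi \quad \textup{and} \quad \zeta(t) > 0 \qquad \textup{for } p_j < t < p_j+1.
\end{equation}
For $0 \le \sigma < \pi/2$, put $g_\sigma = \zeta \cos\sigma - \xi \sin\sigma$.
For $(s,t) \in \cP$, we have
\begin{equation}
\label{e:halfplane}
g_\sigma(t) > g_\sigma(s) \iff \beta(s,t) \in (\sigma,\sigma+\pi) + 2\pi\bZ.
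\end{equation}
Call $s \in [p_j,p_j+1)$ \emph{$\sigma$-steep} if $\beta(s,t) \ge \sigma$ for all $t > s$ sufficiently close to $s$.
This is a condition on the real number $\beta$, not on its class modulo $2\pi$.
The first hypothesis of the next lemma is what removes that ambiguity.

\begin{lem}
\label{lem:steep}
Let $0 \le \tau \le \sigma < \pi/2$ and $p_j \le r < t < p_j+1$.
Suppose that $g_\tau(t) > g_\tau(s)$ for all $s \in [p_j,t)$, and that $g_\sigma(t) > g_\sigma(r)$.
Then $[r,t)$ contains a $\sigma$-steep point.
\end{lem}

\begin{proof}
By \eqref{e:start} and \eqref{e:halfplane}, we have $\beta(p_j,t) \in (\tau,\pi)$.
By \eqref{e:halfplane} and continuity in the first variable, $\beta(s,t) \in (\tau,\tau+\pi)$ for all $s \in [p_j,t)$.

Let $s$ be the last point at which $g_\sigma$ attains its minimum on $[r,t]$.
Then $s < t$, and $\beta(s,u) \in (\sigma,\sigma+\pi) + 2\pi\bZ$ for all $u \in (s,t]$.
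Of these intervals, only $(\sigma,\sigma+\pi)$ meets $(\tau,\tau+\pi)$, so it contains $\beta(s,t)$.
By continuity in the second variable, it contains $\beta(s,u)$ for all $u \in (s,t]$.
Thus $s$ is $\sigma$-steep.
\end{proof}

Suppose that $g_\sigma(u) > 0$ for some $u \in (p_j,p_j+1)$.
Apply the lemma with $\tau = \sigma$, with $r = p_j$, and with $t$ equal to the first point at which $g_\sigma$ attains its maximum on $[p_j,u]$.
It shows that $[p_j,u)$ contains a $\sigma$-steep point.
By \eqref{e:start}, any given $u$ satisfies $g_\sigma(u) > 0$ once $\sigma$ is small.
Hence there exists $0 < \sigma_0 < \pi/2$ such that
\[
S(\sigma) = \inf \{ s : s \textup{ is $\sigma$-steep} \}
\]
is defined for $0 \le \sigma \le \sigma_0$ and for both values of $j$.
The function $S$ is nondecreasing, and $S(\sigma) \to S(0) = p_j$ as $\sigma \to 0$.
The same argument shows that $g_\sigma \le 0$ on $[p_j,S(\sigma)]$.
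Since $\zeta \ge 0$, this means that
\begin{equation}
\label{e:cone}
\xi + i\zeta \in \overline\Sigma(0,\sigma) \quad \textup{on } [p_j,S(\sigma)], \qquad 0 < \sigma \le \sigma_0.
\end{equation}

Let $X(\sigma)$ and $Z(\sigma)$ denote the maxima of $\xi$ and $\zeta$ on $[p_j,S(\sigma)]$.
These functions are nondecreasing and vanish at $\sigma=0$.
However wild the curve may be, they behave like the coordinates of a convex arc parametrized by its tangent angle, in the following sense.

\begin{lem}
\label{lem:slope}
If $0 \le \sigma < \sigma' \le \sigma_0$, then
\[
(Z(\sigma') - Z(\sigma)) \cos\sigma' \le (X(\sigma') - X(\sigma)) \sin\sigma'.
\]
\end{lem}

\begin{proof}
Suppose not.
Then $Z(\sigma') > Z(\sigma)$.
Let $t$ be the first point of $[p_j,S(\sigma')]$ at which $\zeta(t) = Z(\sigma')$, so that $t > S(\sigma)$.
Choose $r \in [p_j,S(\sigma)]$ with $\xi(r) = X(\sigma)$.
Since $\zeta(r) \le Z(\sigma)$ and $\xi(t) \le X(\sigma')$,
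\[
g_{\sigma'}(t) - g_{\sigma'}(r) \ge (Z(\sigma') - Z(\sigma)) \cos\sigma' - (X(\sigma') - X(\sigma)) \sin\sigma' > 0.
\]
As $g_0 = \zeta$, Lemma \ref{lem:steep} applies with $\tau = 0$.
It gives a $\sigma'$-steep point less than $t \le S(\sigma')$, contrary to the definition of $S(\sigma')$.
\end{proof}

We now restore the index $j$.
Call $\sigma \in (0,\sigma_0]$ a \emph{gate} at $\phi$ if
\[
\im\big(e^{-i(\phi+\sigma)}(x-y)\big) < 0 \quad \textup{for all } x \in \gamma([p_0,S_0(\sigma)]), \ y \in \gamma([p_1,S_1(\sigma)]).
\]

\begin{prop}
\label{prop:gate}
Let $0 < \sigma_1 \le \sigma_0$.
If $(0,\sigma_1]$ contains no gate at $\phi$, then $[\phi,\phi+\sigma_1] \subset \Phi$.
\end{prop}

\begin{proof}
For $x = \gamma(r_0)$ and $y = \gamma(r_1)$, we have
\begin{equation}
\label{e:difference}
e^{-i\phi}(x-y) = 2R - \zeta_0(r_0) - \zeta_1(r_1) + i\big(\xi_0(r_0) + \xi_1(r_1)\big).
\end{equation}
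Define
\[
\Gamma(\sigma) = 2R - Z_0(\sigma) - Z_1(\sigma) + i\big(X_0(\sigma) + X_1(\sigma)\big),
\]
and write $e^{-i\sigma}\Gamma(\sigma) = U(\sigma) + iV(\sigma)$.
Thus $U(0) = 2R$ and $V(0) = 0$.
If $r_j \in [p_j,S_j(\sigma)]$ for $j=0,1$, then \eqref{e:difference} gives $\im(e^{-i(\phi+\sigma)}(x-y)) \le V(\sigma)$.
Since there is no gate, it follows that $V \ge 0$ on $[0,\sigma_1]$.

Let $0 \le \sigma < \sigma' \le \sigma_1$.
Summing Lemma \ref{lem:slope} over $j=0,1$ gives $\re(e^{-i\sigma'}(\Gamma(\sigma') - \Gamma(\sigma))) \ge 0$.
Therefore
\[
U(\sigma') \ge \re\big(e^{-i\sigma'}\Gamma(\sigma)\big) = U(\sigma)\cos(\sigma'-\sigma) + V(\sigma)\sin(\sigma'-\sigma) \ge U(\sigma)\cos(\sigma'-\sigma).
\]
Dividing $[0,\sigma]$ into $n$ equal parts yields $U(\sigma) \ge 2R\cos^n(\sigma/n)$.
Letting $n \to \infty$, we obtain $U(\sigma) \ge 2R$ for all $\sigma \in [0,\sigma_1]$.

Finally, choose $r_j \in [p_j,S_j(\sigma)]$ with $\xi_j(r_j) = X_j(\sigma)$.
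Since $\zeta_j(r_j) \le Z_j(\sigma)$, equation \eqref{e:difference} gives
\[
\re\big(e^{-i(\phi+\sigma)}(x-y)\big) \ge U(\sigma) \ge 2R.
\]
But $|x-y| \le 2R$.
Hence $x-y = 2Re^{i(\phi+\sigma)}$, and $\phi+\sigma \in \Phi$.
\end{proof}

Each statement in this section has a mirror image, in which we follow $\gamma$ backward.
To obtain it, apply the statement to the curve $\tilde\gamma(t) = \overline{\gamma(-t)}$.
This curve has chord angle $\tilde\alpha(s,t) = \pi - \alpha(-t,-s)$, which again satisfies the identity in Lemma \ref{lem:hopf}.
It has $\tilde\Phi = -\Phi$ and $\tilde p(-\phi) = -p(\phi)$.

\section{The Trapping Property}
\label{sec:trapping}

Suppose that $\gamma$ is not a convex curve of constant width, so that $\Phi \ne \bR$.
Let $J = [\phi_0,\phi_1]$ be a component of $\Phi$, which may be a single point.
Since $\Phi$ is $\pi$-periodic, $\phi_1 - \phi_0 < \pi$.
For $j=0,1$, put
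\[
J_j = p(J+j\pi), \qquad C_j = \gamma(J_j) = x(J+j\pi).
\]
By Lemma \ref{lem:param},
\begin{equation}
\label{e:order}
p(\phi_0) \le p(\phi_1) \le p(\phi_0+\pi) \le p(\phi_1+\pi) \le p(\phi_0)+1,
\end{equation}
and each $J_j$ is a compact interval of length less than $1$.
The intervals $I_j$ will be slight enlargements of the $J_j$, extending to a gate at each end.
We begin by choosing the constant $c$.

\begin{lem}
\label{lem:contact}
There exists $c > 0$ such that the closed $c$-neighborhoods $N_j$ of $J_j$ have length less than $1$, and \textup{(T3)} holds with $N_j$ in place of $I_j$.
\end{lem}

\begin{proof}
If not, then let $c \to 0$ and pass to a convergent sequence of pairs of chords which violate (T3).
For each $j$, the parameters $s_j$ and $t_j$ have a common limit in $J_j$, and the two limits have the same image under $\gamma$.
By \eqref{e:order}, all four parameters then converge modulo $1$ to a point $q$, where either $q = p(\phi_1) = p(\phi_0+\pi)$ or $q = p(\phi_1+\pi) = p(\phi_0+2\pi)$.

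In the first case, $p(\phi_0) < q < p(\phi_1+\pi)$ by Lemma \ref{lem:param}, so $q$ is interior to $J_0 \cup J_1 \subset p(\Phi)$.
In the second case, $q$ is likewise interior to $J_1 \cup (J_0+1)$.
By Lemma \ref{lem:diameters}(c), the angle between the two chords is eventually less than $\pi/2$, a contradiction.
\end{proof}

Since $J$ is a component of $\Phi$, Proposition \ref{prop:gate} gives a sequence of gates $\sigma_n^+ \to 0$ at $\phi_1$.
Its mirror image gives a sequence of backward gates $\sigma_n^- \to 0$ at $\phi_0$.
Suppressing $n$ from the notation, put $\phi_+ = \phi_1 + \sigma_n^+$ and $\phi_- = \phi_0 - \sigma_n^-$.
Let $S_j^+ \ge p(\phi_1+j\pi)$ and $S_j^- \le p(\phi_0+j\pi)$ be the corresponding values of $S_j$ and of its mirror image, and put
\[
C_j^- = \gamma([S_j^-,p(\phi_0+j\pi)]), \qquad C_j^+ = \gamma([p(\phi_1+j\pi),S_j^+]).
\]
The parameter intervals of these arcs shrink to points as $n \to \infty$.
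By the definition of $S$, by \eqref{e:cone}, and by the definition of a gate, respectively, we have:
\begin{itemize}
\item[(G1)] There are points $q \ge S_j^+$ arbitrarily close to $S_j^+$ such that $\alpha(q,t) \ge \phi_+ + \pi/2 + j\pi$ for all $t > q$ near $q$.
There are points $q \le S_j^-$ arbitrarily close to $S_j^-$ such that $\alpha(s,q) \le \phi_- + \pi/2 + j\pi$ for all $s < q$ near $q$.
\item[(G2)] If $z \in C_j^-$, then $x(\phi_0+j\pi) - z \in \overline\Sigma(\phi_- + \pi/2 + j\pi, \, \phi_0 + \pi/2 + j\pi)$.
The mirror statement holds for $C_j^+$.
\item[(G3)] If $x \in C_0^+$ and $y \in C_1^+$, then $\im(e^{-i\phi_+}(x-y)) < 0$.
If $x \in C_0^-$ and $y \in C_1^-$, then $\im(e^{-i\phi_-}(x-y)) > 0$.
\end{itemize}
The next lemma extends (G3) to the whole arcs $\widehat C_j = C_j^- \cup C_j \cup C_j^+ = \gamma([S_j^-,S_j^+])$.

\begin{lem}
\label{lem:sector}
For all large $n$, we have $\phi_+ - \phi_- < \pi$, and $x - y \in \Sigma(\phi_-,\phi_+)$ whenever $x \in \widehat C_0$, $y \in \widehat C_1$, and $|x-y| \ge c$.
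\end{lem}

\begin{proof}
The first assertion is clear.
Put $T_n(z) = \im(e^{-i\phi_+}z)$.
By mirror symmetry, it suffices to show that $T_n(x-y) < 0$ for all the pairs in question, once $n$ is large.
Suppose not.
Along a subsequence, there are $x_n \in \widehat C_0$ and $y_n \in \widehat C_1$ with $|x_n-y_n| \ge c$ and $T_n(x_n-y_n) \ge 0$, and these converge to points $x(\psi)$ and $y(\psi')$ with $\psi,\psi' \in J$.

First we identify the limit.
By Lemma \ref{lem:diameters}(a), $x(\psi) - y(\psi') = \lambda e^{i\psi} + \mu e^{i\psi'}$ with $\lambda,\mu \ge 0$, and these are not both zero.
The inequality $T_n(x_n-y_n) \ge 0$ becomes
\[
\lambda \sin(\phi_1-\psi) + \mu \sin(\phi_1-\psi') \le 0
\]
in the limit.
As $0 \le \phi_1-\psi, \ \phi_1-\psi' < \pi$, both terms vanish.
Hence $x(\psi) - y(\psi')$ is a positive multiple of $e^{i\phi_1}$, and at least one of $\psi,\psi'$ equals $\phi_1$.
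Both limit points therefore lie on the diameter in direction $\phi_1$.
They are extreme points, so $x_n \to x(\phi_1)$ and $y_n \to y(\phi_1)$.

Next we claim that for large $n$, either $x_n \in C_0^+$ or $T_n(x_n) \le T_n(x(\phi_1))$.
Consider the indices with $x_n \notin C_0^+$.
If $x_n \in C_0$, write $x_n = x(\psi_n)$ with $\psi_n \in J$; otherwise $x_n \in C_0^-$, and we put $\psi_n = \phi_0$.
In both cases $x(\psi_n) \to x(\phi_1)$, so $\limsup (\phi_1 - \psi_n) \le \pi/3$ by Lemma \ref{lem:diameters}(b).
By \eqref{e:between} and (G2),
\[
x(\phi_1) - x_n \in \overline\Sigma(\psi_n - \sigma_n^- + \pi/2, \ \phi_1 + \pi/2).
\]
For large $n$, every direction in this sector lies within $\pi/2$ of $\phi_+ + \pi/2$, so $T_n \ge 0$ on it.
This proves the claim.
The same argument, with all angles increased by $\pi$, shows that either $y_n \in C_1^+$ or $T_n(y_n) \ge T_n(y(\phi_1))$.

Replace $x_n$ by $x(\phi_1)$ if $x_n \notin C_0^+$, and replace $y_n$ by $y(\phi_1)$ if $y_n \notin C_1^+$.
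This does not decrease $T_n(x_n-y_n)$, and it produces a pair in $C_0^+ \times C_1^+$ which contradicts (G3).
\end{proof}

\begin{proof}[Proof of the Trapping Property]
Take $c$ from Lemma \ref{lem:contact}.
Fix $n$ so large that Lemma \ref{lem:sector} applies and $[S_j^-,S_j^+]$ lies in the interior of $N_j$ for $j=0,1$.
The set
\[
O = \{ (s_0,s_1) : |\gamma(s_0)-\gamma(s_1)| < c \ \textup{ or } \ \gamma(s_0)-\gamma(s_1) \in \Sigma(\phi_-,\phi_+) \}
\]
is open and contains the compact set $[S_0^-,S_0^+] \times [S_1^-,S_1^+]$.
By (G1), we can choose $q_j^- \le S_j^-$ and $q_j^+ \ge S_j^+$, and then $\eta > 0$, so that the intervals $I_j = [q_j^- - \eta, \, q_j^+ + \eta]$ satisfy $I_j \subset N_j$ and $I_0 \times I_1 \subset O$, and so that
\begin{align*}
\alpha(s,q_j^-) &\le \phi_- + \pi/2 + j\pi && \textup{for } q_j^- - \eta \le s < q_j^-, \\
\alpha(q_j^+,t) &\ge \phi_+ + \pi/2 + j\pi && \textup{for } q_j^+ < t \le q_j^+ + \eta.
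\end{align*}
The two inclusions give (T3) and (T2).

For (T1), put $\rho = \min_{s \in \bR} |\gamma(s+\eta) - \gamma(s)|$, which is positive.
Consider the path of chords in $I_j$ with the following three legs:
\begin{enumerate}
\item $(s,q_j^-)$, as $s$ decreases from $q_j^-$ to $q_j^- - \eta$;
\item $(s,s+\eta)$, as $s$ increases from $q_j^- - \eta$ to $q_j^+$; and
\item $(q_j^+,t)$, as $t$ decreases from $q_j^+ + \eta$ to $q_j^+$.
\end{enumerate}
The chord angle is at most $\phi_- + \pi/2 + j\pi$ on the first leg and at least $\phi_+ + \pi/2 + j\pi$ on the third.
On the second leg, the chords have length at least $\rho$.
Hence $I_j$ turns through $(\phi_- + \pi/2 + j\pi, \, \phi_+ + \pi/2 + j\pi)$ at scale $\rho$.
\end{proof}

\end{document}
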